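# The minimalist conjecture for random Weierstrass equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose the five coefficients of $dy^2=f_3x^3+f_2x^2+f_1x+f_0$ at random among the integers in $[-T,T]$. We prove unconditionally that, as $T\to\infty$, half of these curves have $2^\infty$-Selmer corank $0$, half have corank $1$, and the average corank is $1/2$. In particular, 100% have rank at most $1$. The same holds for the curves of naive height at most $T$, twisted by integers of size only $T^{o(1)}$. The proof goes through a form of Smith's theorem on quadratic twists that applies even when the twists are much smaller than the discriminant.

## 1. Introduction

The *minimalist conjecture* says that almost every member of a family of elliptic curves has the smallest rank allowed by the generic rank and the root number. Bettin, David and Delaunay [BDD] start from this conjecture and compute average root numbers in non-isotrivial families, several of the form $wy^2=f(t,x)$. The ranks in those families remain conjectural. Here we prove the conjecture, in its Selmer form, for some natural non-isotrivial families.

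Let $\kappa(E)$ be the $\mathbb Z_2$-corank of $\mathrm{Sel}_{2^\infty}(E/\mathbb Q)$, and let $W(E)$ be the root number. Then $\operatorname{rank}E(\mathbb Q)\le\kappa(E)$, and $W(E)=(-1)^{\kappa(E)}$ by Monsky [Mon].

### Previous results

* **All curves, ordered by naive height.** Bhargava and Shankar [BS2] proved that the average rank is less than $0.885$, that at least 83.75% of curves have rank at most $1$, and that at least 20.62% have rank $0$. At least 66.48% satisfy the Birch–Swinnerton-Dyer rank conjecture [BSZ].
* **Twists of one fixed curve.** Smith [Sm1, Sm2] proved that $\kappa(E^d)$ is $0$ for half of the integers $d$ and $1$ for half. The curve is fixed, and the constants in his estimates depend on it.
* **Non-isotrivial surfaces.** Average root numbers are known in special cases, and conditionally in general [Hel, BDD]. For special surfaces, infinitely many fibres of prescribed rank are known [Zyw].

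To my knowledge, the 50%–50% law was not known in any non-isotrivial family over $\mathbb Q$ whose parameters have polynomially related sizes.

### New results

Call a growing finite family *minimalist* if the proportions with $\kappa=0$ and with $\kappa=1$ both tend to $1/2$, and the mean of $\kappa$ tends to $1/2$. Equations that do not define elliptic curves are always omitted.

**Theorem A.** *The family*
$$dy^2=f_3x^3+f_2x^2+f_1x+f_0,\qquad d,f_0,\dots,f_3\in\mathbb Z\cap[-T,T],$$
*is minimalist as $T\to\infty$.*

**Theorem B.** *Fix $C\ge1$. The family*
$$dy^2=x^3+Ax+B,\qquad A,B,d\in\mathbb Z,\quad |A|^3,B^2\le T,\quad |d|\le D,$$
*is minimalist as $T\to\infty$, uniformly for $\exp((\log T)^{4/5})\le D\le T^C$.*

We can also count each isomorphism class once. Write $E$ as $y^2=x^3+Ax+B$ with $A,B\in\mathbb Z$ and no prime satisfying both $p^4\mid A$ and $p^6\mid B$. Let $g$ be the largest integer with $g^2\mid A$ and $g^3\mid B$, and put
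$$\mathrm{Ht}_\theta(E)=g^{\theta-6}\max(|A|^3,B^2).$$
The naive height is the case $\theta=6$. For $0<\theta<6/5$ the count is dominated by individual twist families, and Smith's theorem applies. From $\theta=6/5$ onward, every $j$-invariant has density zero.

**Theorem C.** *When all elliptic curves over $\mathbb Q$ are ordered by $\mathrm{Ht}_{6/5}$, half have $\kappa=0$ and half have $\kappa=1$.*

For a general elliptic surface we need a longer range of twists.

**Theorem D.** *Let $y^2=x^3+a_2(t)x^2+a_4(t)x+a_6(t)$, with $a_i\in\mathbb Z[t]$, have surjective $2$-adic Galois representation over $\mathbb Q(t)$. Suppose its discriminant has a simple root. Among the twists by $|d|\le\exp((\log T)^{11})$ of the fibres at integers $|t|\le T$, the proportions with $\kappa=0$ and with $\kappa=1$ both tend to $1/2$.*

In all four theorems it follows that root numbers are equidistributed, that 100% of the curves have rank at most $1$, and that 100% of those with root number $+1$ have rank $0$.

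A recent preprint [OAI] proves that if $\kappa(E)\le1$, then the rank and analytic rank equal $\kappa(E)$ and the Tate–Shafarevich group is finite. See also [BT] for $\kappa=0$. Combined with that result, our theorems show that **half of the curves have rank $0$, half have rank $1$, and 100% satisfy the Birch–Swinnerton-Dyer rank conjecture**. In Theorems A and B the average rank is then exactly $1/2$. The proofs below use neither these preprints nor Smith's theorems.

The twist parameter is essential to the method. We do not prove the conjecture for the naive height itself, or for a single untwisted surface.

### The uniform theorem

For large $X$ put
$$L=\log X,\qquad Y_0=\exp(L^{2/3}),\qquad Y_1=\exp(L^{3/4}).$$
Let $E:y^2=x^3+a_2x^2+a_4x+a_6$ have integer coefficients $|a_i|\le X$ and discriminant $\Delta\neq0$. Call a prime $p\nmid2\Delta$ *inert* if the cubic is irreducible modulo $p$. Put $s(E)=\dim\mathrm{Sel}_2(E)+\omega(\Delta)$, where $\omega$ counts distinct prime factors. Call $E$ *$X$-regular* if:

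* **(R1)** the $2$-adic Galois image is $\mathrm{GL}_2(\mathbb Z_2)$;
* **(R2)** $s(E)\le L^{1/10}$;
* **(R3)** the sum of $1/p$ over inert $p\in(Y_0,Y_1]$ is at least $(\log L)/50$;
* **(R4)** some prime $p_0>L$ divides $\Delta$ exactly once.

**Theorem 1.** *Fix $k\ge3$, and let $X$ be sufficiently large in terms of $k$. If $E$ is $X$-regular and $Y_1\le D\le X$, there is a set $\mathcal B$ of $O_k(DL^{-1/100})$ integers such that*
$$\sum_{\substack{0<|d|\le D,\ d\notin\mathcal B\\ \kappa(E^d)\ge1}}2^{(k-2)(\kappa(E^d)-1)}\le5D.$$

The proof has four steps.

1. On a grid of twists, the groups $\mathrm{Sel}_{2^k}$ are kernels of specializations of one matrix over a group ring (§2).
2. The iterated differences of this matrix are given by Frobenius traces of monomial Artin representations (§3). Their dimension is independent of the Selmer rank, and no lower obstruction needs to vanish. This is the source of the uniformity.
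3. A large sieve gives cancellation in these traces (§4).
4. A first-moment computation then bounds the corank (§5). We never need the distribution of $\mathrm{Sel}_2$.

Grids and iterated differences over cubes of twists are Smith's idea [Sm1]. Twisting by inert primes comes from Mazur and Rubin [MR3]. The auxiliary primes and the matrix over a group ring are modelled on [MR1, MR2]. The reciprocity computation in §3 is a higher-order analogue of Morgan's formula for the variation of the Cassels–Tate pairing [Mor]. Section 4 follows the method of Linnik and Duke–Kowalski [DK].

We write $G_K$ for an absolute Galois group. We fix decomposition groups $G_\nu\subset G_{\mathbb Q}$, with inertia groups $I_\nu$. The symbol $\mathbb E$ denotes an average, and $e(z)=e^{2\pi iz}$.

## 2. A matrix over a group ring

Fix $k\ge3$ and put $\Lambda=\mathbb Z/2^{k+1}$. Let $E_*/\mathbb Q$ be an elliptic curve with $2$-adic Tate module $\mathbb T$. Put $V=E_*[2]$, and assume $\mathrm{Gal}(\mathbb Q(V)/\mathbb Q)=S_3$. Suppose we are given disjoint finite sets of places $\Sigma,\mathcal P,\mathcal Q$ with the following properties.

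* We have $2,\infty\in\Sigma$, and $E_*$ has good reduction outside $\Sigma\cup\mathcal P$.
* At each $p\in\mathcal P$, the module $V$ is unramified and Frobenius has order $3$ on it.
* At each $\ell\in\mathcal Q$, Frobenius interchanges the two elements of some basis of $E_*[2^{k+1}]$.
* The map $\mathrm{Sel}_2(E_*)\to\bigoplus_{\ell\in\mathcal Q}H^1_{\rm ur}(\mathbb Q_\ell,V)\cong\mathbb F_2^r$ is an isomorphism, where $r=|\mathcal Q|$.

Let $F$ be the compositum of the quadratic fields that are unramified outside $\mathcal P$ and split at every place of $\Sigma\cup\mathcal Q$. Put $G=\mathrm{Gal}(F/\mathbb Q)$ and $R=\Lambda[G]$. The ring $R$ is local with residue field $\mathbb F_2$.

A finite $R$-module $N$ is a Galois module through $G$. Every composition factor of $\mathbb T\otimes N$ is $V$. The Weil pairing makes $\mathbb T\otimes N$ Cartier dual to $\mathbb T\otimes N^\vee$, where $N^\vee=\mathrm{Hom}(N,\Lambda)$. We first describe the local cohomology.

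**At $p\in\mathcal P$.** We have $H^0(\mathbb Q_p,V)=0$. Local duality and the Euler characteristic formula give $H^i(\mathbb Q_p,V)=0$ for all $i$. Hence $H^i(\mathbb Q_p,\mathbb T\otimes N)=0$ for all $i$.

**At $\nu\in\Sigma$.** Here $G_\nu$ acts trivially on $N$. Let $\mathcal K_\nu(N)\subset H^1(\mathbb Q_\nu,\mathbb T\otimes N)$ be the Kummer image of $E_*(\mathbb Q_\nu)\otimes N$. Decomposing $N$ into cyclic groups and applying Tate duality shows that $\mathcal K_\nu(N)$ and $\mathcal K_\nu(N^\vee)$ are exact annihilators. If $N'\subset N$, then $\mathcal K_\nu(N^\vee)\to\mathcal K_\nu(N'^\vee)$ is onto. Dually,
$$\text{the preimage of }\mathcal K_\nu(N)\text{ in }H^1(\mathbb Q_\nu,\mathbb T\otimes N')\text{ is }\mathcal K_\nu(N').\tag{1}$$

**At $\ell\in\mathcal Q$.** Suppose Frobenius interchanges $e_1$ and $e_2$. Taking determinants gives $\ell\equiv-1\pmod{2^{k+1}}$, so $\Lambda(e_1-e_2)\cong\mu_{2^{k+1}}$ over $\mathbb Q_\ell$. Let $\eta\in H^1(\mathbb Q_\ell,\mathbb T\otimes\Lambda)$ be the image of the Kummer class of $\ell$ under this inclusion. Let $\xi$ generate $H^1_{\rm ur}\cong\Lambda$.

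The Frobenius-equivariant homomorphisms $I_\ell\to\mathbb T\otimes N$ correspond to the $(-1)$-eigenspace $(e_1-e_2)\otimes N$. Inflation–restriction therefore gives
$$H^1(\mathbb Q_\ell,\mathbb T\otimes N)=\xi N\oplus\eta N,$$
naturally in $N$. Denote the two coordinates by $\mathrm{ur}_\ell$ and $\mathrm{ram}_\ell$.

The local Tate pairing is symmetric and perfect. The class $\xi$ is isotropic because it is unramified. The class $\eta$ is isotropic because the Weil pairing vanishes on a cyclic submodule. After rescaling $\xi$, the pairing between classes for $N$ and $N^\vee$ is thus
$$(a,b)\longmapsto(\mathrm{ur}_\ell\,a,\mathrm{ram}_\ell\,b)+(\mathrm{ram}_\ell\,a,\mathrm{ur}_\ell\,b).\tag{2}$$

Let $S(N)\subset H^1(\mathbb Q,\mathbb T\otimes N)$ consist of the classes that lie in $\mathcal K_\nu(N)$ for $\nu\in\Sigma$ and are unramified outside $\Sigma\cup\mathcal P\cup\mathcal Q$. No condition is imposed at $\mathcal Q$. We have maps $\mathrm{ur},\mathrm{ram}:S(N)\to N^r$.

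**Proposition 2.** *For every $N$, the map $\mathrm{ur}:S(N)\to N^r$ is bijective. There is a matrix $M\in\mathrm{Mat}_r(R)$, independent of $N$, with $\mathrm{ram}=M\circ\mathrm{ur}$. For every character $\chi:G\to\{\pm1\}$, the specialization $M(\chi)$ is alternating modulo $2^k$, and*
$$\mathrm{Sel}_{2^j}(E_*^\chi)\cong\ker\big(M(\chi)\text{ on }(\mathbb Z/2^j)^r\big)\qquad(1\le j\le k).$$

*Proof.* By Poitou–Tate duality [MR1, Theorem 2.3.4], the images of $S(N)$ and $S(N^\vee)$ in the local cohomology at $\mathcal Q$ are exact annihilators. Their orders therefore have product $|N|^{2r}$.

For $N=\mathbb F_2$, the image has order $2^r$. A class that vanishes at $\mathcal Q$ lies in $\mathrm{Sel}_2(E_*)$, so it is zero by the choice of $\mathcal Q$. Thus $S(\mathbb F_2)=\mathrm{Sel}_2(E_*)$, and $\mathrm{ur}$ is bijective on it.

We prove injectivity in general by induction on $|N|$. Choose an exact sequence $0\to N'\to N\to\mathbb F_2\to0$, and let $a\in S(N)$ satisfy $\mathrm{ur}(a)=0$. Its image in $S(\mathbb F_2)$ is zero, so it comes from a class $a'$ for $N'$. This class is unramified outside $\Sigma\cup\mathcal P\cup\mathcal Q$, since inertia acts trivially there. By (1), $a'\in S(N')$. As $\mathrm{ur}(a')=0$, induction gives $a'=0$.

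Hence $|S(N)|\le|N|^r$, and likewise for $N^\vee$. The first paragraph forces equality, so $\mathrm{ur}$ is bijective. Define $M$ using $N=R$. Naturality under the maps $R\to N$ gives $\mathrm{ram}=M\circ\mathrm{ur}$ for all $N$.

Now take $N=(\mathbb Z/2^j)(\chi)$. The conditions defining $S(N)$, together with $\mathrm{ram}=0$, are exactly the Selmer conditions for $E_*^\chi$. Finally, reciprocity and (2), applied to $N=\Lambda(\chi)$, give $M(\chi)+M(\chi)^{\mathsf T}=0$ modulo $2^{k+1}$. Hence $v^{\mathsf T}M(\chi)v=0$ modulo $2^k$ for all $v$. ∎

Write $M=\sum_{g\in G}M_g\,g$. For $x_1,\dots,x_t\in\mathrm{Hom}(G,\mathbb F_2)$ define
$$\Theta(x_1,\dots,x_t)=\sum_gx_1(g)\cdots x_t(g)M_g\ \in\mathrm{Mat}_r(\mathbb F_2).$$
This is multilinear. Put $\chi_i=(-1)^{x_i}$. For $t\le k$ and any character $\chi$ of $G$,
$$\sum_{I\subset\{1,\dots,t\}}(-1)^{|I|}M\Big(\chi\prod_{i\in I}\chi_i\Big)=\sum_gM_g\chi(g)\prod_i(1-\chi_i(g))\equiv2^t\Theta(x_1,\dots,x_t)\pmod{2^{t+1}}.\tag{3}$$

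## 3. Differences are Frobenius traces

Let $t\ge2$. Let $P_1,\dots,P_t$ be disjoint subsets of $\mathcal P$ such that $\sqrt{pp'}\in F$ whenever $p,p'$ lie in the same $P_i$. Write $x_{pp'}:G\to\mathbb F_2$ for the corresponding character.

A *cube* is a tuple $\mathfrak c=(p_i,p_i')_{1\le i<t}$ with $p_i\ne p_i'$ in $P_i$. Fix linearly independent $v,w\in\mathbb F_2^r$, and put
$$\gamma_{\mathfrak c}(x)=w^{\mathsf T}\Theta(x_{p_1p_1'},\dots,x_{p_{t-1}p_{t-1}'},x)\,v.$$

**Proposition 3.** *The cubes can be divided into at most $2^r$ classes with the following property. If $\mathfrak c,\mathfrak c_0$ lie in the same class, there is a representation $\pi$ of $G_{\mathbb Q}$ by signed permutation matrices, of dimension $2^{2^{t+1}}$, such that:*

1. *$\pi$ is unramified outside $\Sigma$, $\mathcal Q$ and the primes occurring in $\mathfrak c,\mathfrak c_0$;*
2. *for all $q,q'\in P_t$,*
$$(-1)^{\gamma_{\mathfrak c}(x_{qq'})+\gamma_{\mathfrak c_0}(x_{qq'})}=\operatorname{tr}\pi(\mathrm{Frob}_q)\operatorname{tr}\pi(\mathrm{Frob}_{q'});$$
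3. *if the prime $p_1$ of $\mathfrak c$ does not occur in $\mathfrak c_0$, then every irreducible constituent of $\pi$ is ramified at $p_1$.*

*Proof.* All cochains below take values in $\mathbb F_2$-vector spaces, and $\partial$ is the coboundary. We regard local invariants as elements of $\mathbb F_2$.

**The classes.** The characters $x_{p_ip_i'}$ define a quotient $G_{\mathfrak c}\cong(\mathbb Z/2)^{t-1}$ of $G$, with dual basis $g_1,\dots,g_{t-1}$. Put $N_{\mathfrak c}=\mathbb F_2[G_{\mathfrak c}]$, with the bilinear form that makes the group elements orthonormal. Then $U_{\mathfrak c}=V\otimes N_{\mathfrak c}$ has a perfect Galois-invariant pairing $\langle\ ,\ \rangle$.

By Proposition 2 we can choose cocycles $a_{\mathfrak c},b_{\mathfrak c}$ with classes in $S(N_{\mathfrak c})$ and
$$\mathrm{ur}(a_{\mathfrak c})=v,\qquad\mathrm{ur}(b_{\mathfrak c})=g_1\cdots g_{t-1}w.$$
The Brauer class $[a_{\mathfrak c}\cup b_{\mathfrak c}]\in H^2(\mathbb Q,\mathbb F_2)$ has invariant zero outside $\mathcal Q$. It therefore takes at most $2^r$ values. Sort the cubes by this value.

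**The representation.** Let $\mathfrak c,\mathfrak c_0$ lie in the same class. Let $U$ be the orthogonal sum $U_{\mathfrak c}\oplus U_{\mathfrak c_0}$, and put $a=(a_{\mathfrak c},a_{\mathfrak c_0})$ and $b=(b_{\mathfrak c},b_{\mathfrak c_0})$. The two Brauer classes cancel, so $a\cup b=\partial\psi$ for a continuous $\psi:G_{\mathbb Q}\to\mathbb F_2$.

For $p\in\mathcal P$ there is a unique $z_p\in U$ with $b|_{G_p}=\partial z_p$. Then
$$\psi_p=\psi+a\cup z_p$$
is a homomorphism $G_p\to\mathbb F_2$. For $p\notin\Sigma\cup\mathcal P\cup\mathcal Q$, the cocycles $a,b$ vanish on $I_p$, so $\psi|_{I_p}$ is a homomorphism. Add to $\psi$ finitely many quadratic characters of odd prime conductor. In this way we arrange that every $\psi_p$ is unramified, and that $\psi|_{I_p}=0$ for $p\notin\Sigma\cup\mathcal P\cup\mathcal Q$.

On the complex vector space with basis $(\mathbf e_z)_{z\in U}$, define
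$$\pi(\sigma)\mathbf e_z=(-1)^{\psi(\sigma)+\langle a(\sigma),\sigma z\rangle}\,\mathbf e_{\sigma z+b(\sigma)}.$$
The cocycle identities and the relation $\psi(\sigma\tau)=\psi(\sigma)+\psi(\tau)+\langle a(\sigma),\sigma b(\tau)\rangle$ show that $\pi$ is a representation. At a prime outside the set in (1), inertia acts trivially on $U$, and $a,b,\psi$ vanish on it. This proves assertion 1.

For $q\in P_t$, the operator $\mathrm{Frob}_q-1$ is invertible on $U$. The permutation underlying $\pi(\mathrm{Frob}_q)$ therefore has the single fixed point $z_q$. Hence
$$\operatorname{tr}\pi(\mathrm{Frob}_q)=(-1)^{\psi_q(\mathrm{Frob}_q)}.\tag{4}$$

**Reciprocity.** Assertion 2 is now clear for $q=q'$. Let $q\ne q'$ and $x=x_{qq'}$. Adjoining $x$ gives a quotient $G_{\mathfrak c}\times\langle g_t\rangle$ of $G$. Its group ring over $\mathbb F_2$ is $N'=N_{\mathfrak c}\oplus\delta N_{\mathfrak c}$, where $\delta=1+g_t$ and $\delta^2=0$.

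The class in $S(N')$ with $\mathrm{ur}=v$ reduces modulo $\delta$ to the class of $a_{\mathfrak c}$. It is therefore represented by a cocycle $a_{\mathfrak c}+\delta a'_{\mathfrak c}$. The cocycle condition reads $\partial a'_{\mathfrak c}=x\cup a_{\mathfrak c}$.

Write the image of $M$ in $\mathrm{Mat}_r(N')$ as $M_0+\delta M_1$, with $M_0,M_1$ over $N_{\mathfrak c}$. At the places of $\Sigma\cup\mathcal Q$ the character $x$ vanishes, so $a'_{\mathfrak c}$ is a local cocycle there. It satisfies the Kummer conditions at $\Sigma$. At $\mathcal Q$ it has $\mathrm{ur}=0$ and $\mathrm{ram}=M_1v$.

By (2), the sum $\sum_{\ell\in\mathcal Q}\mathrm{inv}_\ell(a'_{\mathfrak c}\cup b_{\mathfrak c})$ is the coefficient of $g_1\cdots g_{t-1}$ in $w^{\mathsf T}M_1v$. This equals the coefficient of $g_1\cdots g_t$ in $w^{\mathsf T}(M_0+\delta M_1)v$, which is $\gamma_{\mathfrak c}(x)$.

Do the same for $\mathfrak c_0$, and put $a'=(a'_{\mathfrak c},a'_{\mathfrak c_0})$. The cochain
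$$\zeta=a'\cup b+x\cup\psi$$
is a $2$-cocycle, since both terms have coboundary $x\cup a\cup b$. Its local invariants are as follows.

* At $\Sigma$ they vanish, because $x$ vanishes and the Kummer conditions are isotropic.
* At $\mathcal Q$ they sum to $\gamma_{\mathfrak c}(x)+\gamma_{\mathfrak c_0}(x)$.
* At $p\in\mathcal P$ we have $\zeta=\partial(a'\cup z_p)+x\cup\psi_p$. Since $\psi_p$ is unramified, the invariant is $\psi_p(\mathrm{Frob}_p)$ if $p\in\{q,q'\}$, and zero otherwise.
* At every other prime all the cochains are unramified, so the invariant vanishes.

The invariants sum to zero. Together with (4), this proves assertion 2.

**Ramification.** Let $K$ be generated by $\mathbb Q(V)$ and the numbers $\sqrt{p_ip_i'}$ from both cubes. We claim that the homomorphism
$$(a_{\mathfrak c},b_{\mathfrak c}):G_K\to U_{\mathfrak c}^2\tag{5}$$
is onto. Its image is Galois-stable. An inertia element at $p_i$ acts trivially on $V$ and as $g_i$ on $N_{\mathfrak c}$, so the image is an $N_{\mathfrak c}$-submodule. By Nakayama's lemma it suffices to show that it maps onto $V^2$.

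The two resulting $V$-valued cocycles represent the Selmer classes with coordinates $v$ and $w$. These are linearly independent. They remain so on $G_K$: the group $\mathrm{Gal}(K/\mathbb Q)$ has a normal subgroup of order $3$ with no nonzero invariants on $V$, so $H^1(\mathrm{Gal}(K/\mathbb Q),V)=0$. Since $V$ is simple with endomorphism ring $\mathbb F_2$, independence implies surjectivity onto $V^2$. This proves the claim.

Suppose $p_1$ does not occur in $\mathfrak c_0$. Choose $\iota\in I_{p_1}$ acting as $g_1$ on $U_{\mathfrak c}$. It acts trivially on $U_{\mathfrak c_0}$. By (5) there are $\sigma,\sigma'\in G_K$ with
$$b_{\mathfrak c}(\sigma)=0,\qquad\langle(1+g_1)a_{\mathfrak c}(\sigma),b_{\mathfrak c}(\sigma')\rangle=1.$$
The commutator $\tau=\iota\sigma\iota^{-1}\sigma^{-1}\in G_K$ satisfies $a(\tau)=((1+g_1)a_{\mathfrak c}(\sigma),0)$ and $b(\tau)=0$. The definition of $\pi$ now gives
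$$\pi(\tau)\pi(\sigma')=-\pi(\sigma')\pi(\tau).$$
On a subrepresentation unramified at $p_1$, the element $\tau$ acts trivially. Such a subrepresentation must therefore be zero. ∎

## 4. A large sieve

**Lemma 4.** *For each $m\ge2$ there is a constant $C_m$ with the following property. Let $\pi_1,\dots,\pi_J$ be representations of $G_{\mathbb Q}$ by signed permutation matrices of dimension $m$. Suppose that:*

* *$\pi_i$ is unramified at the primes not dividing a positive integer $Z_i\le Z$, where $Z\ge2$;*
* *each $\pi_i$ shares an irreducible constituent with at most $\mu$ of the $\pi_j$;*
* *$P\subset(y,2y]$ is a set of primes dividing no $Z_i$, where $y\ge C_m$.*

*If $h$ is a positive integer with $y^h\ge(JZ)^{C_m}$, and $|\alpha_q|\le1$, then*
$$\sum_i\Big|\sum_{q\in P}\alpha_q\operatorname{tr}\pi_i(\mathrm{Frob}_q)\Big|^{2h}\ll_m\mu\,(h\log2y)^{m^2}(2hy^2)^h.$$

*Proof.* Let $\lambda_i$ be the completely multiplicative function with $\lambda_i(p)=\operatorname{tr}\pi_i(\mathrm{Frob}_p)$ if $p>m^4$ and $p\nmid Z_i$, and $\lambda_i(p)=0$ otherwise. Put $N=(2y)^h$ and
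$$\Gamma_{ij}=\sum_n\lambda_i(n)\lambda_j(n)e^{-n/N}.$$
Since $|\lambda_i(p)|\le m$ and $e^{-n/N}\ll(N/n)^{1+1/\log N}$, we always have $\Gamma_{ij}\ll_mN(\log N)^{m^2}$.

Suppose $\pi_i$ and $\pi_j$ share no constituent. Both are self-dual, so $\pi_i\otimes\pi_j$ has no invariants. Being a signed permutation representation, it is then a sum of representations induced from nontrivial quadratic characters. Thus $L(s,\pi_i\otimes\pi_j)$ is a product of entire Hecke $L$-functions. Their conductors are $Z^{O_m(1)}$, since the fields involved have bounded degree and are unramified outside $Z_iZ_j$.

On $\Re s\ge3/4$, the series $\sum\lambda_i(n)\lambda_j(n)n^{-s}$ equals this $L$-function times a holomorphic function of size $Z^{O_m(1)}$. Indeed, each of the $O_m(\log Z)$ omitted primes contributes a bounded factor, and every other prime contributes $1+O_m(p^{-3/2})$. Mellin inversion and the convexity bound give $\Gamma_{ij}\ll_mZ^{O_m(1)}N^{3/4}$.

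For large $C_m$ it follows that $\sum_j|\Gamma_{ij}|\ll_m\mu N(\log N)^{m^2}$. By duality,
$$\sum_i\Big|\sum_{n\le N}\beta_n\lambda_i(n)\Big|^2\ll_m\mu N(\log N)^{m^2}\sum_n|\beta_n|^2$$
for all complex $\beta_n$. Take $\beta$ to be the $h$-fold Dirichlet convolution of $\alpha$. Then $\sum|\beta_n|^2\le h!\,|P|^h\le(hy)^h$, and the lemma follows. ∎

## 5. Proof of Theorem 1

Implied constants may depend on $k$. Put $n=k-1$.

### Step 1: boxes

Divide $(Y_0,\infty)$ into consecutive intervals $(y,(1+1/L)y]$. Call an interval *sparse* if it contains fewer than $y/L^4$ inert primes. Put $d$ into $\mathcal B$ in any of the following cases.

* $p_0\mid d$. This accounts for $O(D/L)$ integers.
* $\omega(d)>L^{1/10}$. This accounts for $O(D/L)$, because $\sum_{d\le D}2^{\omega(d)}\ll DL$.
* $pp'\mid d$ for two primes, possibly equal, in one interval. This accounts for $O(D(\log L)/L)$.
* $d$ is divisible by an inert prime in a sparse interval. There are $O(L^2)$ relevant intervals, so this accounts for $O(D/L^2)$.
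* $d$ has fewer than $n$ inert prime factors above $Y_0$.

For the last case, let $\omega'(d)$ count the inert prime factors in $(Y_0,Y_1]$. The Halberstam–Richert bound for nonnegative multiplicative functions [HT, Theorem 01] and (R3) give
$$\sum_{d\le D}2^{-\omega'(d)}\ll D\exp\Big(-\tfrac12\sum_{\substack{Y_0<p\le Y_1\\p\text{ inert}}}\frac1p\Big)\le DL^{-1/100}.$$
So this case accounts for $O(DL^{-1/100})$ integers.

Write each remaining $d$ as $d_0p_1\cdots p_n$, where $p_1<\dots<p_n$ are its $n$ smallest inert prime factors above $Y_0$. Let each $p_i$ vary over all inert primes in its interval $(y_i,(1+1/L)y_i]$. The resulting set of integers is the *box* of $d$. Distinct boxes are disjoint, and their union has at most $(2+o(1))D$ elements.

Fix a box. Let $\mathcal P$ be the set of its varying primes. Let $\Sigma$ consist of $\infty$ and the primes dividing $2\Delta d_0$. These sets are disjoint, and $|\Sigma|\ll L^{1/10}$.

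### Step 2: auxiliary primes and cells

Partition each side of the box according to square classes at all places of $\Sigma$. Within a resulting sub-box, all twists have the same $2$-Selmer conditions. They therefore have the same group $\mathrm{Sel}_2\subset H^1(\mathbb Q,V)$, where $V=E[2]$. These conditions differ from those of $E$ only at $\Sigma$. By (R2), the dimension $r$ of this group satisfies
$$r\ll L^{1/10}.$$

Let $K=\mathbb Q(E[2^{k+1}])$. *We claim that every nonzero $a\in\mathrm{Sel}_2$ has nonzero restriction to $G_K$.*

Suppose the restriction vanishes. By (R1), $a$ is then a class on $\mathrm{GL}_2(\mathbb Z_2)$. On the level-two congruence subgroup it is a conjugation-equivariant homomorphism to $V$. Since $p_0\nmid d$, the twist $E^d$ has reduction type $\mathrm I_1$ at $p_0$, so $a$ is unramified there. By Tate's uniformization, inertia at $p_0$ acts, in a suitable basis, through all the matrices $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$.

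Thus $a$ kills $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$. By equivariance it also kills $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ and $-1$. These three matrices topologically generate the level-two subgroup of $\mathrm{SL}_2(\mathbb Z_2)$. The homomorphism therefore factors through the determinant, and equivariance forces it to vanish. Hence $a\in H^1(S_3,V)=0$, proving the claim.

For $a\ne0$ we conclude that $a(G_K)=V$. So there is $\sigma\in G_{\mathbb Q}$ that interchanges two basis elements of $E[2^{k+1}]$ and has $a(\sigma)\notin(\sigma-1)V$.

By [LMO], every conjugacy class of a Galois number field $K'\neq\mathbb Q$ is the Frobenius class of an unramified prime of size at most $|\mathrm{disc}\,K'|^{O(1)}$. Apply this to the field generated by $K$, the field cut out by $a$, and $\sqrt{\prod_{p\in\Sigma}p}$. It has bounded degree and discriminant $X^{O(1)}$. We obtain a prime $\ell\le X^{O(1)}$ outside $\Sigma$ at which $a$ is nonzero. Its Frobenius has order $2$ on $V$, so $\ell\notin\mathcal P$.

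Repeating this $r$ times produces a set $\mathcal Q$ as in §2. It works for every twist in the sub-box, since the negative of an interchange of basis elements is again such an interchange.

Partition the sides further by square classes at $\mathcal Q$. In each new sub-box choose an element $d_*$, and apply §2 to $E_*=E^{d_*}$. Every twist in this sub-box is $E_*^\chi$ for a character $\chi$ of $G$.

By (3) with $t=1$, we have $M((-1)^x)\equiv M(1)+2\Theta(x)\pmod4$, with $\Theta$ linear. So one last partition of each side, into at most $2^{r^2}$ parts, makes $M(\chi)\bmod4$ constant. Call the resulting products *cells*. On each cell, $|\mathrm{Sel}_4|$ is constant.

A box contains at most $\exp(O(L^{1/5}))$ cells. Adding the smallest cells to $\mathcal B$, at a total cost of $O(D/L)$ integers, we may assume that each remaining cell $P_1\times\dots\times P_n$ satisfies
$$|P_i|\ge y_i\exp(-O(L^{1/5})).\tag{6}$$

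### Step 3: cancellation on a cell

**Claim.** *There is $c=c(k)>0$ such that, if $3\le j\le k$ and $v,w\in\mathbb Z^r$ are independent modulo $2$, then*
$$\mathbb E_\chi\,e\big(w^{\mathsf T}M(\chi)v/2^j\big)\ll\exp(-cL^{7/30}).\tag{7}$$

Put $t=j-1$, and fix all coordinates after the first $t$. Apply Cauchy–Schwarz once in each of the first $t$ coordinates, and use (3). The $2^t$-th power of the absolute value of the average is at most
$$\mathbb E_{(p_i,p_i')_{i<t}}\ \mathbb E_{q,q'\in P_t}(-1)^{w^{\mathsf T}\Theta(x_{p_1p_1'},\dots,x_{qq'})v}.\tag{8}$$
Let $J_0=\prod_{i<t}|P_i|^2$ be the number of outer tuples.

Choose a reference cube $\mathfrak c_0$ in each class of Proposition 3. Discard the tuples with some $p_i=p_i'$. Also discard the cubes whose $p_1$ occurs in their reference cube. By (6), the discarded proportion is $O(2^r/\min|P_i|)\ll\exp(-L^{2/3}/2)$.

Fix a class and a prime $q_0\in P_t$. Put $\alpha_q=(-1)^{\gamma_{\mathfrak c_0}(x_{qq_0})}$, which does not depend on the cube within the class. By Proposition 3 and the linearity of $\gamma_{\mathfrak c_0}$, the inner average in (8) equals $|P_t|^{-2}S_{\mathfrak c}^2$, where
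$$S_{\mathfrak c}=\sum_{q\in P_t}\alpha_q\operatorname{tr}\pi_{\mathfrak c}(\mathrm{Frob}_q).$$

If the prime $p_1$ of $\mathfrak c$ does not occur in $\mathfrak c'$, then $\pi_{\mathfrak c'}$ is unramified at $p_1$, while every constituent of $\pi_{\mathfrak c}$ is ramified there. So Lemma 4 applies with
$$\mu=2J_0/|P_1|,\qquad\log(JZ)\ll(r+1)L\ll L^{11/10}.$$
Since $\log y_t\ge L^{2/3}$, we may take $h\asymp L^{13/30}$. Hölder's inequality bounds the contribution of this class to (8) by
$$|P_t|^{-2}\Big(\frac1{J_0}\sum_{\mathfrak c}|S_{\mathfrak c}|^{2h}\Big)^{1/h}\ll L^{O(1)}\Big(\frac{y_t}{|P_t|}\Big)^2|P_1|^{-1/h}\le\exp\big(O(L^{1/5})-c'L^{7/30}\big)$$
for some $c'>0$. There are at most $2^r$ classes, and $7/30>1/5$. This proves (7).

### Step 4: the first moment

If $r=0$, then $\kappa=0$ throughout the cell, so assume $r\ge1$. Let $e_j(\chi)$ be the number of elements of exact order $2^j$ in $\mathrm{Sel}_{2^j}(E_*^\chi)$. Then $e_2$ is constant on the cell. By Proposition 2,
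$$e_k(\chi)=2^{-kr}\sum_{v\not\equiv0\ (2)}\ \sum_w e\big(w^{\mathsf T}M(\chi)v/2^k\big),\qquad v,w\in(\mathbb Z/2^k)^r.$$

Given $v$, write $w=\lambda v+2^{k-j}w'$, where either $j=0$ or $v,w'$ are independent modulo $2$. Since $M(\chi)$ is alternating, the summand equals $e(w'^{\mathsf T}M(\chi)v/2^j)$. By (7), the terms with $j\ge3$ contribute $O(2^{kr}\exp(-cL^{7/30}))=o(1)$ to the mean.

The other $w$ form the subgroup $\langle v\rangle+2^{k-2}(\mathbb Z/2^k)^r$, of order $2^{k-2}4^r$. Their sum equals this order if $M(\chi)v\equiv0\pmod4$, and is zero otherwise. There are $2^{(k-2)r}e_2$ such $v$. Therefore
$$\mathbb E_\chi\,e_k(\chi)=2^{k-2}e_2+o(1)\le2^{k-2}|\mathrm{Sel}_4|+o(1).$$

There is no rational $2$-torsion, so $\mathrm{Sel}_{2^j}=\mathrm{Sel}_{2^\infty}[2^j]$. If $\kappa\ge1$, it follows that
$$e_k\ge\tfrac12|\mathrm{Sel}_{2^k}|\ge\tfrac12\,2^{(k-2)\kappa}|\mathrm{Sel}_4|.$$
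Cancelling the constant $|\mathrm{Sel}_4|$ gives
$$\mathbb E_\chi\,\mathbf 1_{\kappa\ge1}\,2^{(k-2)(\kappa-1)}\le2+o(1).$$
The cells contain at most $(2+o(1))D$ integers in all. Summing over them proves Theorem 1. ∎

## 6. The families

For Theorem A, take $X=T^3$ and $D=T$. The base curves are
$$E:y^2=x^3+f_2x^2+f_1f_3x+f_0f_3^2,\qquad\Delta=16f_3^2\operatorname{disc}f.$$
For Theorem B, take $X=T^C$ and the base curves $y^2=x^3+Ax+B$.

In both cases the family consists of the twists $E^d$ with $0<|d|\le D$, and $Y_1\le D\le X$. Each parameter ranges over an interval of length at least a fixed positive power of $X$. Congruence conditions to moduli below a small power of $X$ therefore have their expected densities. Averages in the next two lemmas are over the base curves.

**Lemma 5.** *We have $\mathbb E\,s(E)^2\ll(\log L)^2$, and all but a proportion $O(L^{-1/6})$ of the base curves are $X$-regular. Moreover, let $\mathcal E$ be any set of at most $Y_1$ primes. For all but a proportion $O(L^{-1/4})$ of the base curves, some prime $p>Y_1$ outside $\mathcal E$ divides $\Delta$ exactly once.*

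*Proof.* For $p\ge5$, the condition $p\,\|\,\Delta$ has density $1/p+O(p^{-2})$. Apply an upper-bound sieve with the primes in $(Y_1,X^c]\setminus\mathcal E$, for a small $c>0$. The proportion of curves with no such prime is $O(\log Y_1/L)=O(L^{-1/4})$. This gives the last assertion and (R4).

The condition that $p$ is inert has density $1/3+O(1/p)$. The sum in (R3) therefore has mean $(\log L)/36+O(1)$ and variance $O(1/Y_0)$. Chebyshev's inequality gives (R3).

A closed subgroup of $\mathrm{GL}_2(\mathbb Z_2)$ that surjects modulo $8$ is the whole group. The generic curve in each family has full image, so (R1) fails only on a thin set. By the Cohen–Serre large-sieve bound [Ser, §13], a thin subset of $\mathbb Z^m$ has $O(N^{m-1/2}\log N)$ points in any cube of side $N$. So (R1) fails for a proportion $O(X^{-c})$.

By Chebyshev's inequality, (R2) follows from the moment bound, which we now prove. Only $O(1)$ primes above $X^c$ divide $\Delta$, so congruence counting gives $\mathbb E\,\omega(\Delta)^2\ll(\log L)^2$.

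In Theorem B, the mean of $|\mathrm{Sel}_2(E)|$ is bounded by [BS1]. Non-minimal equations contribute only a convergent sum over the scaling factor. This settles that case.

In Theorem A, let $K_f=\mathbb Q[x]/(f)$. Standard $2$-descent gives
$$s(E)\le\dim\mathrm{Cl}(K_f)[2]+O(\omega(\Delta))\ll\log|\Delta|.\tag{9}$$
Reducible $f$ form a thin set, so by (9) we may ignore them.

Bhargava [Bha, Theorem 5] proved that $\sum|\mathrm{Cl}(K)[2]|\ll N$, summed over cubic fields with $|\mathrm{disc}\,K|\le N$. The orders of $K$, counted by index, have Dirichlet series $\zeta_K(s)\zeta(2s)\zeta(3s-1)/\zeta_K(2s)$ [DW]. At $s=3/2$ this is bounded uniformly in $K$. So $K$ has $O((N/|\mathrm{disc}\,K|)^{3/4})$ orders of absolute discriminant at most $N$. Cubic orders correspond to $\mathrm{GL}_2(\mathbb Z)$-classes of irreducible binary cubic forms. Partial summation now gives
$$\sum_{\text{classes }[f],\ |\operatorname{disc}f|\ll T^4}|\mathrm{Cl}(K_f)[2]|\ll T^4.\tag{10}$$

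Put $Z=L^{20}$. The discriminant is quadratic in $f_0$, with leading coefficient $-27f_3^2$. Separating the case $|f_3|\le TZ^{-1/4}$ shows that $|\operatorname{disc}f|\le T^4/Z$ for a proportion $O(Z^{-1/4})$ of the forms.

Any other form is equivalent to only $O(Z^4)$ forms in the box. To see this, factor $f=l_1l_2l_3$ into complex linear forms with $\|l_i\|\ll T^{1/3}$. The lower bound on the discriminant gives $|\det(l_i,l_j)|\gg T^{2/3}Z^{-1/2}$ for $i\ne j$. If $f\circ\gamma$ also lies in the box, then
$$\|l_1\gamma\|\,|\det(l_2,l_3)|\le\prod_i\|l_i\gamma\|\ll T.$$
Hence $\|l_1\gamma\|\ll T^{1/3}Z^{1/2}$, and likewise for $l_2\gamma$. Solving for $\gamma$ gives $\|\gamma\|\ll Z$, as required.

By (10), we conclude that $|\mathrm{Cl}(K_f)[2]|>Z^5$ for a proportion $O(L^{-5})$ of the forms. With (9), this gives the moment bound. ∎

**Lemma 6.** *Let $\mathcal D$ be the set of all integers, or of all squarefree integers, in $[1,D]$. For either choice of sign,*
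$$\mathbb E\Big|\sum_{d\in\mathcal D}W(E^{\pm d})\Big|=o(D).$$

*Proof.* Fix an integer $z\ge3$, and put $P=\prod_{p\le z}p^{z+3}$. Let $m=m(E)\le X^5$ be the product of the primes $p>z$ of multiplicative reduction. Ignore those $d$ that are divisible by $p^z$ for some $p\le z$, by $p^2$ for some $p>z$, or by a prime $p>z$ dividing $\Delta$.

For the remaining $d$, the local root numbers of $E^{\pm d}$ behave as follows [Roh].

* At $p\le z$ they are determined by $E$ and $d\bmod P$.
* At $p>z$ dividing $d$ they equal $\left(\frac{-1}p\right)$. The product of these is determined by $d\bmod P$.
* At $p\mid m$ they equal those of $E$ times $\left(\frac{\pm d}p\right)$.
* At all other places they equal those of $E$.

So there is a function $\phi:\mathbb Z/P\to\{0,\pm1\}$, depending on $E$, such that
$$\sum_{d\in\mathcal D}W(E^{\pm d})=\sum_{1\le d\le D}\phi(d)\Big(\frac dm\Big)+O\Big(\frac Dz+D\sum_{p\mid\Delta,\ p>z}\frac1p\Big).\tag{11}$$
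The error has mean $O(D/z)+o(D)$.

Fix one of the finitely many possible $\phi$, and call the main term $S_m$. Take $h=\lceil10L/\log D\rceil\ll L^{1/4}$. The large sieve for primitive Dirichlet characters gives
$$\sum_{\substack{m\le X^5\\m\text{ odd, squarefree}}}|S_m|^{2h}\le2D^h\sum_{n\le D^h}\tau_h(n)^2\le2D^{2h}(1+11L)^{h^2}.$$
Hence, for large $X$, at most $\exp(L^{3/5})$ values of $m$ have $|S_m|>D/z$ for some $\phi$. Let $\mathcal E$ be the set of their prime factors, so that $|\mathcal E|\le Y_1$.

By Lemma 5, almost every $m(E)$ has a prime factor outside $\mathcal E$. For these curves $|S_{m(E)}|\le D/z$. Let $X\to\infty$ and then $z\to\infty$. ∎

**Proof of Theorems A and B.** Comparing local conditions gives $\kappa(E^d)\ll s(E)+\omega(d)$. By Lemma 5, the mean square of $\kappa$ over all pairs $(E,d)$ is $O((\log L)^2)$.

Fix $k\ge3$. The pairs with $E$ not regular, or with $d\in\mathcal B$, have density $O_k(L^{-1/100})$. By Cauchy–Schwarz they contribute $o(1)$ to the mean of $\kappa$. For $\kappa\ge2$ we have
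$$\kappa-1\le2^{-(k-2)}\,2^{(k-2)(\kappa-1)}.$$
Theorem 1 therefore gives $\limsup\mathbb E\max(\kappa-1,0)\le10\cdot2^{-k}$. Since $k$ is arbitrary, this mean tends to zero.

Thus $\kappa\le1$ for 100% of the pairs, and the other pairs contribute $o(1)$ to the mean of $\kappa$. By Lemma 6 and the identity $W=(-1)^\kappa$, the corank is odd for half of the pairs. ∎

**Proof of Theorem C.** Each curve corresponds to a unique triple $(A_0,B_0,g)$, where $(A,B)=(g^2A_0,g^3B_0)$. Here $g\geq 1$ is squarefree, and no prime satisfies both $p^2\mid A_0$ and $p^3\mid B_0$. Its height is $H_0g^{6/5}$, where $H_0=\max(|A_0|^3,B_0^2)$.

There are $\asymp N^{5/6}\log N$ curves of height at most $N$. Fix a small $\epsilon>0$. Those with $H_0\notin[N^\epsilon,N^{1-\epsilon}]$ form a proportion $O(\epsilon)$.

Split the remaining range of $H_0$ into $O_\epsilon(\log N)$ intervals $(T/(1+\epsilon),T]$. In each interval, replace the height condition by $g\le D=(N/T)^{5/6}$. This affects a further proportion $O(\epsilon)$.

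Each piece lies in a family of Theorem B, with $C=1/\epsilon$, whose size is $O(N^{5/6})$. So it contains $o(N^{5/6})$ curves with $\kappa\ge2$. By Lemma 6 its root numbers sum to $o(N^{5/6})$. Sum over the pieces and let $\epsilon\to0$. ∎

**Proof of Theorem D.** Take $X=D=\exp((\log T)^{11})$. We check that almost every fibre is $X$-regular.

Hilbert irreducibility gives (R1). The descent bound (9) gives $s(E)\ll\log T$, hence (R2). Sieving with the simple roots of $\Delta(t)$ modulo primes in $(L,T^c]$ gives (R4).

For (R3), apply the effective Chebotarev theorem [LO] to $\mathbb Q(E[2])$, whose discriminant is $T^{O(1)}$. For $x\ge Y_0$, the number of inert primes up to $x$ is
$$\tfrac13\mathrm{Li}(x)+O\big(x^\beta+x\exp(-c\sqrt{\log x})\big),$$
where $\beta$ is a possible exceptional zero. By Stark [Sta], such a zero belongs to the quadratic field $\mathbb Q(\sqrt{\Delta(t)})$. By the Landau–Page theorem, at most one of these quadratic fields has a zero above $1-c/\log T$.

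Only $o(T)$ values of $t$ give that field, because the pairs $(t,t')$ with $\Delta(t)\Delta(t')$ a square form a thin set. For the other $t$, partial summation gives (R3).

Theorem 1, with $k$ arbitrarily large, now shows that $\kappa\le1$ for 100% of the pairs $(t,d)$. Finally, (R4) gives $m>1$ in (11). The main term there is $O(Pm)=o(D)$, because $m$ is coprime to $P$ and $m\le T^{O(1)}$. For large fixed $z$, the error again has mean $O(D/z)+o(D)$. So the two parities are equally frequent. ∎

## References

* [BDD] S. Bettin, C. David, C. Delaunay, *Non-isotrivial elliptic surfaces with non-zero average root number*, J. Number Theory 191 (2018).
* [Bha] M. Bhargava, *The density of discriminants of quartic rings and fields*, Ann. of Math. 162 (2005).
* [BS1] M. Bhargava, A. Shankar, *Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves*, Ann. of Math. 181 (2015).
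* [BS2] M. Bhargava, A. Shankar, *The average size of the 5-Selmer group of elliptic curves is 6, and the average rank is less than 1*, arXiv:1312.7859.
* [BSZ] M. Bhargava, C. Skinner, W. Zhang, *A majority of elliptic curves over $\mathbb Q$ satisfy the Birch and Swinnerton-Dyer conjecture*, arXiv:1407.1826.
* [BT] A. Burungale, Y. Tian, *A rank-zero 2-converse to the Gross–Zagier and Kolyvagin theorem for elliptic curves*, arXiv:2611.11566.
* [DW] B. Datskovsky, D. Wright, *The adelic zeta function associated to the space of binary cubic forms II*, J. reine angew. Math. 367 (1986).
* [DK] W. Duke, E. Kowalski, *A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations*, Invent. Math. 139 (2000).
* [HT] R. Hall, G. Tenenbaum, *Divisors*, Cambridge, 1988.
* [Hel] H. Helfgott, *On the behaviour of root numbers in families of elliptic curves*, arXiv:math/0408141.
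* [LMO] J. Lagarias, H. Montgomery, A. Odlyzko, *A bound for the least prime ideal in the Chebotarev density theorem*, Invent. Math. 54 (1979).
* [LO] J. Lagarias, A. Odlyzko, *Effective versions of the Chebotarev density theorem*, in *Algebraic Number Fields*, Academic Press, 1977.
* [MR1] B. Mazur, K. Rubin, *Kolyvagin systems*, Mem. Amer. Math. Soc. 168 (2004).
* [MR2] B. Mazur, K. Rubin, *Organizing the arithmetic of elliptic curves*, Adv. Math. 198 (2005).
* [MR3] B. Mazur, K. Rubin, *Ranks of twists of elliptic curves and Hilbert's tenth problem*, Invent. Math. 181 (2010).
* [Mon] P. Monsky, *Generalizing the Birch–Stephens theorem I*, Math. Z. 221 (1996).
* [Mor] A. Morgan, *Hasse principle for Kummer varieties in the case of generic 2-torsion*, arXiv:2309.02374.
* [OAI] OpenAI, *Goldfeld's analytic density conjecture and the 2-converse for elliptic curves*, preprint, September 2026, github.com/openai/math.
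* [Roh] D. Rohrlich, *Variation of the root number in families of elliptic curves*, Compositio Math. 87 (1993).
* [Ser] J.-P. Serre, *Lectures on the Mordell–Weil Theorem*, Vieweg, 1989.
* [Sm1] A. Smith, *The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II*, J. Amer. Math. Soc. (2026); part I is arXiv:2207.05674.
* [Sm2] A. Smith, *The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture*, arXiv:2503.17619.
* [Sta] H. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).
* [Zyw] D. Zywina, *On the infinitude of elliptic curves over a number field with prescribed small rank*, arXiv:2602.10865.
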